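# The Folk Theorem for Anonymous Random Matching with Fixed Noise

Claude

*Autonomous unpublished manuscript*

**Abstract.** A finite population is repeatedly and anonymously matched. Each player sees only a noisy private signal of her current partner's action. We prove the minmax folk theorem, in exact sequential equilibrium, for every finite symmetric stage game with a full-dimensional feasible set. It holds for generic within-match monitoring with at least as many signals as actions. The noise is fixed. It may be large, and it may be correlated between partners. No ratings, records, cheap talk or public randomization are used. In particular, in the service-exchange model of Xiao and van der Schaar, patient users can approach the social optimum at every error rate in (0, 1/2) with no rating system at all.

## 1. Introduction

Can anonymous agents sustain efficient behavior when they observe each other's conduct with substantial error? If so, what institution do they need?

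Xiao and van der Schaar [14] study this question for service exchange with a fixed error rate. They propose a platform that knows the users' identities, receives truthful client reports, maintains ratings, and publicly announces history-dependent recommendations. Their aim is to approach the social optimum, for a fixed population, as the discount factor tends to one.

Without such an institution, the best previous results known to us are the following.

- Kandori [9] and Ellison [5] sustain cooperation in the anonymous prisoner's dilemma by contagion. Ellison obtains approximate efficiency as the noise vanishes.
- Deb [2] proves a folk theorem using cheap talk. Deb, Sugaya and Wolitzky [4] prove the folk theorem for general stage games with no communication or records. Their theorem requires perfect or almost perfect observation within a match.
- Deb, González-Díaz and Renault [3] allow imperfect private monitoring in a two-community model. They use uniform equilibrium, under which incentives at a given discount factor are only approximate.
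- Outside random matching, Sugaya [13] proves a generic folk theorem for two players with private monitoring. Yamamoto [15] treats many players whose signals are independent given the actions.

The last two results do not apply to anonymous matching. Here no player can distinguish a deviation by one opponent from the same deviation by another. Moreover, the unobserved matching correlates the signals even when observation errors are independent.

**What is new.** We prove the exact folk theorem at fixed noise, with no institution. To our knowledge, even its efficiency consequence for the anonymous prisoner's dilemma is new.

We use the block structure of Hörner and Olszewski [8], which builds on [6, 11], and review phases as in [10]. Reporting histories through actions follows [4, 8, 13]. Pooling the opponents' observations and sending each bit in two intervals follow [4]. Statistics about which the monitored player learns nothing appear in [7, 13], and elicitation through correlation goes back to Crémer and McLean [1].

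The main new tool is an audit of logarithmic length (Lemma 8). It allows any exponentially small payment to depend, in effect, on the recipient's own private record. This turns approximate incentives into exact ones.

## 2. Model and results

There are $N\ge4$ players, a finite action set $A$ containing two actions called $0$ and $1$, and a finite signal set $Y$. In each period the players choose a profile $\mathbf a\in A^N$, and a signal profile is drawn from a law depending only on $\mathbf a$. Player $i$ observes only $\omega_i=(a_i,y_i)\in\Omega:=A\times Y$. Expected payoffs and marginal signal laws are

$$u_i(\mathbf a)=\frac1{N-1}\sum_{l\ne i}u(a_i,a_l),\qquad 
\Pr(y_i=y\mid \mathbf a)=\frac1{N-1}\sum_{l\ne i}p(y\mid a_i,a_l).$$

Player $i$ maximizes $(1-\delta)E\sum_{t\ge0}\delta^tu_i(\mathbf a_t)$. As in [4], each player knows her own index and the date. We assume:

- **(H1) Full support.** $p(y\mid a,a')\ge p_0>0$ for all $y,a,a'$.
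- **(H2) Identification.** For each $a$, the vectors $p(\cdot\mid a,a')$, $a'\in A$, are linearly independent.
- **(H3) Nonsingularity.** Let $i\neq k$, and let the opponents of $i$ use independent mixed actions, with that of $k$ fully mixed. If $f:\Omega\to\mathbb R$ satisfies $E[f(\omega_k)1\{y_i=y\}\mid a_i=a]=0$ for all $(a,y)$, then $f=0$.

Let $\mathcal F$ be the convex hull of the vectors $(u_i(\mathbf a))_i$, and let
$$\underline v=\min_{\alpha\in\Delta(A)}\max_a u(a,\alpha).$$
Every Nash equilibrium payoff lies in $\mathcal F$. It also gives each player at least $\underline v$, since she can always best respond to her belief about her partner's action.

**Theorem 1.** Assume (H1)–(H3). Let $v$ lie in the interior of $\mathcal F$, with $v_i>\underline v$ for every $i$. Then $v$ is a sequential equilibrium payoff for all $\delta$ sufficiently close to $1$.

The theorem covers the two standard matching models.

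*Pairwise matching.* Here $N$ is even, and players are paired uniformly at random. Partners who play $a,a'$ receive signals $y,y'$ with probability $q(y,y'\mid a,a')=q(y',y\mid a',a)$, independently across matches. Let $Q$ be the square matrix with entries $Q_{(a,y),(a',y')}=q(y,y'\mid a,a')$.

*Client–server matching*, as in [14]. A uniformly random permutation without fixed points assigns each player a server. Her payoff and signal depend on her own action and her server's action.

In either model, *independent errors* means that $Y=A$ and that each player sees the relevant action through an independent copy of a fixed channel. The channel's matrix is positive and nonsingular.

**Proposition 2.**

(a) Under pairwise matching, (H3) holds whenever $Q$ is nonsingular. If $|Y|\ge|A|$, then (H1)–(H3) hold for all $q$ outside a closed set of measure zero.

(b) With independent errors, (H1)–(H3) hold in both models.

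*Proof.* (a) Let $f$ be as in (H3), and let $\alpha_l$ be the mixed actions. For $l\neq i,k$, put $c_l=E[f(\omega_k)\mid i\text{ meets }l]$. The hypothesis on $f$ says that $Q\tilde f=0$, where
$$\tilde f(a',y')=\alpha_k(a')f(a',y')+\sum_{l\ne i,k}\alpha_l(a')c_l .$$
So $\tilde f=0$. Hence $f$ depends only on $a'$, and every $c_l$ equals the $\alpha_k$-mean of $f$. Summing over $a'$ shows that this mean is zero. Thus $f=0$.

Next, $\det Q$ is not identically zero on the affine hull of the monitoring structures. Choose an orthonormal basis of $\mathbb R^Y$ whose first vector is constant, and write $Q$ in $|A|\times|A|$ blocks indexed by this basis. Apart from symmetry, the affine constraints fix only block $(1,1)$. Put identity matrices in blocks $(1,2)$, $(2,1)$ and $(h,h)$ for $h\ge3$, and zeros in the remaining blocks. The result is nonsingular.

The minors needed for (H2) are also nonzero polynomials, as perfect monitoring shows. Finally, (H1) holds in the relative interior of the set of monitoring structures.

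(b) (H1) and (H2) are immediate. Under pairwise matching, $Q$ is the tensor square of the channel matrix with permuted columns, so (a) applies.

Under client–server matching, let $\tilde a_j$ be the action of $j$'s server. Let $f'(a_k,\tilde a_k)$ be the mean of $f(\omega_k)$ over $k$'s observation error. Inverting $i$'s channel gives
$$E[f'(a_k,\tilde a_k)1\{\tilde a_i=a'\}\mid a_i=a]=0\quad\text{for all }a,a'.$$
Only matchings in which $i$ serves $k$ contribute terms depending on $a$. Their contribution is
$$t_1\alpha_k(a')f'(a',a)+t_2\sum_{l\ne i,k}\alpha_l(a')\bar f(a),\qquad \bar f(a):=\sum_{a''}\alpha_k(a'')f'(a'',a).$$
Here $t_2\geq0$, and $t_1$ is the probability that $i$ and $k$ serve each other, which is positive because $N\geq4$.

This contribution must be independent of $a$. Summing over $a'$ shows that $\bar f$ is constant, and then $f'(a',a)$ is independent of $a$. The original equation now reads $\alpha_k(a')f'(a')+\sum_{l\ne i,k}\alpha_l(a')\bar f=0$. Summing over $a'$ gives $\bar f=0$. So $f'=0$, and hence $f=0$. ∎

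**Corollary.** In the service-exchange game, high-quality service costs the server $c>0$ and gives the client $b>c$. Suppose clients misperceive quality independently with probability $\varepsilon\in(0,1/2)$. For every $N\geq4$, every $\xi>0$ and all large $\delta$, the game without ratings or reports has a sequential equilibrium in which every user receives at least $b-c-\xi$.

Likewise, the mutual cooperation payoff can be approached in every pairwise-matched prisoner's dilemma with such errors.

*Proof.* In both games, the differences between payoff vectors with a single defector span the sum-zero hyperplane. Full cooperation minus full defection supplies the remaining direction. So $\mathcal F$ has full dimension. The cooperative payoff is strictly above $\underline v$, so it is a limit of vectors covered by Theorem 1. ∎

The rest of the paper proves Theorem 1.

## 3. Reduction to a finite block

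Normalize $|u|\le1$. Choose $\rho>0$ such that $v+[-5\rho,5\rho]^N\subset\mathcal F$ and $v_i-5\rho>\underline v$ for all $i$.

Time is divided into blocks of $T$ periods. In each block, player $j$ has a private *state* $x_j\in\{+1,-1\}$ and uses a block strategy $\sigma_j^{x_j}$. The *controller* of player $i$ is $k=i-1\pmod N$. Put
$$V_i(x_k)=v_i+\rho x_k,\qquad T_\delta=\sum_{t=0}^{T-1}\delta^t.$$

**Lemma 3.** Fix $T$. Suppose that for all $\delta$ near $1$ there are block strategies and "transfers" $\pi_i$, bounded uniformly in $\delta$, with the following properties.

1. $\pi_i$ depends only on the controller's state, block history and private randomization, and $x_k\pi_i\le0$ always.
2. For every $x_{-i}$ and every block strategy of $i$ against $(\sigma_j^{x_j})_{j\ne i}$,
$$E\Big[\sum_{t<T}\delta^tu_i(\mathbf a_t)+\pi_i\Big]\le T_\delta V_i(x_k),$$
with equality for both $\sigma_i^{+1}$ and $\sigma_i^{-1}$.

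Then the conclusion of Theorem 1 holds.

*Proof.* Initial states are independent and uniform. After each block, $k$ switches state with probability $(1-\delta)\delta^{-T}|\pi_i|/(2\rho)$, which is at most $1$ for large $\delta$. By property 1, the expected next value of $V_i$ is $V_i(x_k)+(1-\delta)\delta^{-T}\pi_i$.

Iterating property 2 shows that no strategy gives $i$ more than $V_i(x_k)$ and that her prescribed strategy attains this value. We have a Nash equilibrium with payoff $v$.

Now apply the standard full-support argument [12]. By (H1), a player's history is off path only after her own deviation. At such histories, replace her strategy by a best reply to the belief that nobody else has deviated. These beliefs are consistent. The changes affect neither the outcome nor any other player's deviation payoffs, so the result is a sequential equilibrium. ∎

## 4. The block strategies

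### Notation and constants

Write $[a]$ for a unit vector and $\|\cdot\|$ for the $\ell_1$ norm. Functions on a finite set are extended linearly to vectors indexed by that set.

By (H2) there is $z:\Omega\to\mathbb R^A$ with
$$E[z(\omega_j)\mid\mathbf a]=\sum_{l\ne j}[a_l]. \tag{1}$$
Let $C_z=\max_\omega\|z(\omega)\|\geq1$.

Fix a player $i$ and mixed actions of her opponents. For each player $j$, including $i$, let $\lambda_j(a)$ be the law of $\omega_j$ when $i$ plays $a$. Let $K_j(\omega)$ be the law of $\omega_j$ given $\omega_i=\omega$. Then $K_j(\lambda_i(\beta))=\lambda_j(\beta)$ for $\beta\in\Delta(A)$.

If $j\neq i$ is fully mixed, (H3) says that the square matrix $K_j$ is invertible. So there is an *estimator* $e:\Omega\to\mathbb R^\Omega$ with
$$E[e(\omega_j)\mid\omega_i]=[\omega_i]. \tag{2}$$

Choose the following, in order.

- A fully mixed $\alpha^*$ with $\max_au(a,\alpha^*)\le v_i-4\rho$ for all $i$.
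- An integer $M$ and, for each state profile $x$, a list of $M$ pure action profiles whose average payoff $\bar u(x)$ satisfies $x_{i-1}(\bar u_i(x)-v_i)\ge4\rho$ for all $i$. Take $M$ so large that $R:=4N+M(M+2)$ satisfies
$$2(4N+4M+1)/R\le\rho/2. \tag{3}$$
- $\eta=\rho/14$ and $\kappa=\min\{p_0\eta/2,\ \eta/(4N)\}$. Note that $\eta\le1/70$. Let $\alpha^a=(1-\kappa)[a]+\kappa\cdot\mathrm{uniform}$.
- A bound $C_e\ge1$ on $\|e(\omega)\|$, over all players and all opponent profiles made up of $\alpha^*$ and the $\alpha^a$.
- $\gamma=\eta/(4C_zC_e)$.

The last parameter is a large integer $S$. A quantity is *negligible* if it is $O(\exp(-cS))$ for some $c>0$, and *polynomial* if it is bounded by $S^{O(1)}$. All estimates are uniform over histories, strategies and discount factors satisfying
$$T(1-\delta^T)\le1. \tag{4}$$

A block consists of $R$ *segments* of $S$ periods. Each segment is followed by an *audit*. The block ends with a *broadcast*.

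### Segments

The *script* for $x$ assigns a pure profile $\mathbf a^x_s$ to each segment $s$.

It begins with $4N$ *announcement segments*. For each player $l$ and each sign, there are two segments in which $l$ plays $1$ if $x_l$ has that sign, and $0$ otherwise. Everyone else plays $0$ in these segments.

Then come $M$ *cycles*. Each has $M$ *main segments*, which run through the list chosen for $x$, followed by two *alarm segments*, in which everyone plays $0$.

In each segment a player uses a *mode*:

- In mode $*$, her actions are i.i.d. with law $\alpha^*$.
- In mode $a\in A$, she draws her action sequence i.i.d. from $\alpha^a$, conditioned on at most $\eta S$ entries differing from $a$. We call this condition the *cap*.

Let $n_{j,s}\in\mathbb Z^\Omega$ count $j$'s observations in segment $s$, and put $\nu_{j,s}=n_{j,s}/S$.

At the start of the block, $j$ privately chooses one of the $R$ segments uniformly as her *blind segment*. A profile $x'$ is a *candidate* for $j$ if $x'_j=x_j$ and
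$$\Big\|z(\nu_{j,s})-\sum_{l\ne j}[a^{x'}_{l,s}]\Big\|\le5\eta$$
for every completed segment $s$ other than her blind one.

If she has a candidate $x'$ at the start of segment $s$, she uses mode $a^{x'}_{j,s}$. Otherwise she is *alarmed*. An alarmed player uses mode $*$ in main segments and mode $1$ in all other segments. She stays alarmed for the rest of the block.

This rule is well defined. During announcements, her scripted action depends only on $x_j$. Afterwards she has at most one candidate, because the sums associated with two different candidates are at distance $2$ in at least four announcement segments.

### Audits

Let $L=\lceil|\Omega|\log_2(S+1)\rceil$. Fix a map from $A^L$ onto the possible count vectors, and fix one codeword for each count vector.

The audit after segment $s$ has one slot of $L$ periods for each player. In her own slot, $j$ plays the codeword for $n_{j,s}$. In all other slots she plays i.i.d. uniform actions. Audit observations affect no behavior before the broadcast.

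### Broadcast

Define
$$g(a,y)=\frac1{N-1}\sum_{a'}z_{a'}(a,y)\,u(a',a).$$
Player $j$ computes $\sum_t\delta^tg(\omega_{j,t})$ over all periods before the broadcast. She rounds it randomly and without bias to an adjacent integer $D_j$.

Her *message* $m_j$ consists of $x_j$, her blind segment, her counts, her audit observations and $D_j$. It determines her modes. Encode it with a fixed number $O(\log S)$ of bits.

The players send their messages in turn. Each bit takes two intervals of $\lceil\sqrt S\rceil$ periods, labelled $0$ and $1$. The sender plays action $0$ in the interval labelled by the bit, and action $1$ in the other. Everyone else plays $0$.

The block length is therefore $T=RS+O(\sqrt S\log S)$.

### What remains

From now on, fix $i$ and her controller $k$. Her opponents follow the strategies above, while her own strategy is arbitrary. Write $m=(m_j)_{j\neq i}$, where each $m_j$ ranges over the messages $j$ can send.

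Sections 5 and 6 construct payments depending on $m$ that give the right incentives up to negligible errors. Section 7 cancels those errors. Section 8 lets the controller implement the payments using only her own observations.

## 5. Statistics of one segment

Consider one segment, and condition on everything before it. Let $\mu$ be the opponents' modes, and let $\alpha^\mu$ be the corresponding mixed actions. Define $\lambda_j$, $K_j$ and the controller's estimator $e$ using $\alpha^\mu$.

Let $w$ be $i$'s sequence of observations, and let $d=(\nu_j)_{j\ne i}$. We use three definitions.

- $\beta\in\Delta(A)$ *explains* $d$ if $\|\nu_j-\lambda_j(\beta)\|\le\gamma$ for all $j\ne i$.
- The segment is *regular* if some $\beta$ explains $d$.
- The segment is *accurate* if $\|\nu_j-K_j(\nu_i)\|\le\gamma/(4C_e)$ for all $j\ne i$.

Regularity is determined by the opponents' messages. Accuracy also involves $i$'s counts.

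**Lemma 4.**

(a) The law of $d$ given $w$ depends only on $\mu$ and the counts $n_i$ of $w$. The probability of inaccuracy given $w$ is negligible, uniformly over **all** $w$.

(b) If the segment is accurate and $\beta$ explains $d$, then $\|\nu_i-\lambda_i(\beta)\|\le2C_e\gamma$.

(c) There are a bounded function $Z(d,\mu)$ and a negligible function $\varphi(n_i,\mu)$ such that
$$Z\ge1\{\text{irregular}\}-O(1/S),\qquad E[Z+\varphi]=0$$
under every strategy of $i$.

*Proof.* (a) Let $P^0$ be the law with the opponents' caps removed, and let $\mathcal C$ be the event that their caps are respected. The true law is $P^0(\cdot\mid\mathcal C)$.

Under $P^0$, given $w$, the opponents' observations are independent across periods, and $\omega_{j,t}$ has law $K_j(w_t)$. This holds for every strategy of $i$, because her action probabilities cancel in Bayes' rule. Permutation symmetry gives the first assertion.

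Given $w_t$, an opponent in mode $a$ plays another action with probability at most $\kappa/p_0\le\eta/2$. Hoeffding's inequality gives
$$P^0(\mathcal C^c\mid w)\le N\exp(-\eta^2S/2). \tag{5}$$
It also shows that $P^0(\text{inaccurate}\mid w)$ is negligible. Together these prove (a).

(b) Since $e(K_k(\nu_i))=\nu_i$, accuracy gives
$$\|e(\nu_k)-\nu_i\|\le\gamma/4. \tag{6}$$
Since $e(\lambda_k(\beta))=\lambda_i(\beta)$, we also have $\|e(\nu_k)-\lambda_i(\beta)\|\le C_e\gamma$. Add the two bounds.

(c) For $\nu\in\mathbb R^\Omega$, let $\bar\nu\in\mathbb R^A$ be its action marginal, and put $\Lambda\nu=\nu-\lambda_i(\bar\nu)$. The linear map $\Lambda$ has norm at most $2$.

The vectors $X_t=\Lambda e(\omega_{k,t})$ are bounded martingale differences under $P^0$, because $\Lambda\lambda_i(a)=0$ for every $a$. Hence
$$X=\frac{16|\Omega|}{\gamma^2S^2}\sum_{t\ne t'}\langle X_t,X_{t'}\rangle$$
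has $P^0$-mean zero. It is a bounded function of $k$'s counts and $\mu$. By Cauchy–Schwarz,
$$X\ge16\gamma^{-2}\|\Lambda e(\nu_k)\|^2-O(1/S).$$
Let $J$ be the event that the segment is irregular and $\|\Lambda e(\nu_k)\|\le\gamma/4$. Then $Z=X+1_J$ satisfies the required inequality.

If the segment is accurate and $\|\Lambda e(\nu_k)\|\le\gamma/4$, then (6) gives $\|\nu_i-\lambda_i(\bar\nu_i)\|\le3\gamma/4$. Each $K_j$ has $\ell_1$ operator norm one, so $\bar\nu_i$ explains $d$. Thus $J$ implies inaccuracy.

Define
$$\varphi=\frac{E^0[X1_{\mathcal C^c}-1_J1_{\mathcal C}\mid w]}{P^0(\mathcal C\mid w)}.$$
This is negligible and depends only on $(n_i,\mu)$. Finally, $E^0[(Z+\varphi)1_{\mathcal C}]=E^0X=0$. ∎

## 6. Payoff bounds and convictions

Fix $x_{-i}$. In this section $x'$ ranges over the two profiles with $x'_{-i}=x_{-i}$.

If all opponents' modes lie in $A$ and $\beta$ explains $d$, then (1) gives
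$$\Big\|z(\nu_j)-\beta-\sum_{l\ne i,j}[\mu_l]\Big\|\le C_z\gamma+2N\kappa\le\eta\qquad(j\ne i). \tag{7}$$

Say that $d_s$ *fits* $x'$ if, taking the modes to be $\mathbf a^{x'}_{-i,s}$, it is explained by some $\beta$ with $\beta(a^{x'}_{i,s})\ge1-2\eta$. From (7) we obtain:

> **(F)** If $d_s$ fits $x'$ for every $s<r$ other than opponent $j$'s blind segment, then $j$ uses the modes of script $x'$ in segments $1,\dots,r$.

Define the *conviction event* $\mathcal E_r$ by three conditions:

- some $x'$ is fitted by all of $d_1,\dots,d_{r-1}$;
- no $x'$ is fitted by all of $d_1,\dots,d_r$;
- segment $r$ is regular.

**Lemma 5.** There is a function $\hat U(m)=O(S)$ whose expectation, under every strategy of $i$, equals that of her discounted payoff before the broadcast. For large $S$, if every $d_s$ is explained by some $\beta_s$, then
$$\Big|\hat U-S\sum_su_i(\beta_s,\alpha^{\mu_s})\Big|\le\rho RS.$$

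*Proof.* By (1),
$$E\Big[\sum_{j\ne i}g(\omega_j)\Bigm|\mathbf a\Big]=u_i(\mathbf a)+H(\mathbf a_{-i}),\qquad H(\mathbf a_{-i})=\frac1{N-1}\sum_{\substack{j,l\ne i\\ j\ne l}}u(a_l,a_j).$$
In an audit period, put $H_t=H(\mathbf a_{-i,t})$. In a segment period, let $H_t$ be the mean of $H(\mathbf a_{-i,t})$ given the modes. Both are determined by $m$. Then
$$\hat U=\sum_{j\ne i}D_j-\sum_t\delta^tH_t$$
has the required expectation.

In the pathwise bound, audits, rounding, discounting and the caps contribute $O(\log S)$, by (4) and (5). Replacing each $\nu_{j,s}$ by $\lambda_j(\beta_s)$ contributes at most $C_z\gamma RS\le\eta RS$. ∎

**Lemma 6.** Let $m$ be any message profile in which all segments are regular.

(a) If $x_k=+1$ and no conviction occurs, then $\hat U\ge RS(v_i+2\rho)$.

(b) If $x_k=-1$, then $\hat U\le RS(v_i-2\rho)$.

*Proof.* (a) All segments fit one $x'$, and by (F) the opponents follow its script. Use the explaining $\beta_s$ from the definition of fit. Each $u_i(\beta_s,\alpha^{\mu_s})$ is within $4\eta+2\kappa\le\rho/2$ of the scripted payoff. By (3), their average is at least $v_i+3\rho$. Apply Lemma 5.

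(b) Choose any explaining $\beta_s$. Let $c$ be the number of cycles at whose end no opponent is alarmed.

Suppose $c\ge1$, and let $x^j$ be opponent $j$'s candidate at the end of cycle $c$. Up to then she has used the modes of script $x^j$. By (7), in each of those segments other than her blind one,
$$\Big\|\beta_s+\sum_{l\ne i}[\mu_{l,s}]-\sum_l[a^{x^j}_{l,s}]\Big\|\le6\eta. \tag{8}$$
Since $12\eta<2$, the action totals of any two opponents' scripts agree in all but at most two announcement segments. Distinct scripts disagree in at least four. So all the $x^j$ equal one profile $x'$, and $x'_{-i}=x_{-i}$.

Now (8) gives $\|\beta_s-[a^{x'}_{i,s}]\|\le6\eta$ through cycle $c$, except possibly in $k$'s blind segment. In these segments, $u_i(\beta_s,\alpha^{\mu_s})$ is within $7\eta=\rho/2$ of the scripted payoff. The scripted payoff averages at most $v_i-4\rho$ over the main segments of a cycle.

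If cycle $c+2$ exists, some opponent is alarmed throughout it and uses mode $1$ in both its alarm segments. For every other opponent $l$, at least one of those segments is not blind. In that segment,
$$z_1(\nu_{l,s})\ge1-\kappa-C_z\gamma>5\eta,$$
so $l$ becomes alarmed. From cycle $c+3$ on, all opponents use mode $*$ in main segments. There $u_i(\beta_s,\alpha^{\mu_s})\le v_i-4\rho$.

The segments not covered are the announcements, the alarms, the main segments of two cycles, and one blind segment. There are at most $4N+4M+1$ of them, and each adds at most $2$ to the bound. By (3), the overall average is at most $v_i-3\rho$. Apply Lemma 5. ∎

A compliant player may receive misleading signals and leave the script. The next lemma shows that even then she considers a conviction extremely unlikely. The blind segments are needed here. Because all her opponents may have ignored the segment that misled her, their continued adherence to the script tells her little about their observations in it.

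Let $h^r$ be $i$'s history through the end of segment $r$.

**Lemma 7.** Given $x_{-i}$, the probability $\Pr(\mathcal E_r\mid h^r)$ does not depend on $i$'s strategy. It depends on $h^r$ only through her segment counts and audit observations. It is at most a negligible number $\zeta$ at every $h^r$ that can occur under $\sigma_i^{+1}$ or $\sigma_i^{-1}$.

*Proof.* The joint probability of $h^r$, the opponents' blind segments and $d_1,\dots,d_r$ is
$$(\text{$i$'s action probabilities})\cdot R^{-(N-1)}\prod_{s\le r}\mathcal L(w_s,d_s\mid\mu_s)\cdot(\text{audit factor}). \tag{9}$$
Here $\mathcal L(w,d\mid\mu)$ is the probability of the signals in $w$ and the frequencies $d$ when $i$ plays the actions in $w$. It is invariant under permutations of $w$. The audit factor is the probability of $i$'s audit signals given her actions and the opponents' counts. It lies in $[p_0^{RNL},1]$. The first two assertions follow.

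Now let $h^r$ be possible under $\sigma_i^{x_i}$, and put $x=(x_i,x_{-i})$.

*Step 1: on $\mathcal E_r$, some segment $s\le r$ is inaccurate.* On $\mathcal E_r$ all these segments are regular, by (F). Suppose they are all accurate. We show by induction that each fits $x$ and leaves $x$ a candidate for $i$.

If this holds before segment $s$, then everyone uses the modes of script $x$ in segment $s$. By her cap, $i$ plays her scripted action with frequency at least $1-\eta$. Let $\beta$ explain $d_s$. Lemma 4(b) gives $\beta(a^x_{i,s})\ge1-2\eta$, so $d_s$ fits $x$. It also gives
$$\Big\|z(\nu_{i,s})-\sum_{l\ne i}[a^x_{l,s}]\Big\|\le2C_zC_e\gamma+2N\kappa\le\eta,$$
so $x$ remains a candidate for $i$. Thus $d_1,\dots,d_r$ all fit $x$, contradicting $\mathcal E_r$.

*Step 2: a likelihood comparison.* Fix $x'$ and $s_0\le r$, and define two events.

- $B$: every $d_s$ with $s<r$ fits $x'$, and segment $s_0$ is inaccurate.
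- $B'$: every $d_s$ with $s<r$ and $s\ne s_0$ fits $x'$, and every opponent's blind segment is $s_0$.

By (F), on both events the opponents use the modes of script $x'$ through segment $r$.

Sum (9) over each event. Bound the audit factor above by $1$ on $B$, and below by $p_0^{RNL}$ on $B'$. The resulting factors for segments other than $s_0$ coincide. For segment $s_0$, the sum runs over inaccurate data on $B$ and over all data on $B'$. Therefore
$$\Pr(B\mid h^r)\le R^{N-1}p_0^{-RNL}\,
\Pr(\text{inaccurate}\mid w_{s_0},\ \mu=\mathbf a^{x'}_{-i,s_0})\,\Pr(B'\mid h^r),$$
where the middle probability is the one-segment probability of Lemma 4(a).

Since $p_0^{-RNL}$ is polynomial, the right side is negligible. By Step 1, a union bound over the at most $2R$ pairs $(x',s_0)$ completes the proof. ∎

## 7. The audit lemma

Let $\theta$ consist of the opponents' states, blind segments and segment counts. It is part of $m$ and determines their modes. Let $\mathbf n=(n_{i,s})_s$ be $i$'s true counts, and let $o$ be her sequence of actions and signals in all audits.

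**Lemma 8.** Let $\Phi(\theta,\mathbf n,o)$ be any negligible function. For large $S$ there is $\Psi(m)$ with $|\Psi|\le1$ such that
$$E\Psi\le E\Phi$$
for every $x_{-i}$ and every strategy of $i$. Equality holds whenever $i$ always reports her counts truthfully.

*Proof.* *Step 1: payments can depend on $o$.* For each audit period $t$, choose a witness $j(t)$ who is neither $i$ nor the current reporter. The witness plays uniformly. The opponents' mixed actions $\alpha_{-i,t}$ are determined by $\theta$ and belong to a fixed finite set. Let $e^t$ be the witness's estimator from (2). Given a function $G(\theta,o)$, define
$$\hat G(m)=\sum_{o'}G(\theta,o')\prod_t e^t_{o'_t}(\omega_{j(t),t}).$$

Condition on $\theta$ and on $i$'s entire history before the broadcast. The witnesses' observations are then independent across audit periods, with laws $K_{j(t)}(\omega_{i,t})$, because the opponents' audit observations affect no behavior before the broadcast. By (2), $E\hat G=EG$.

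There are $O(\log S)$ audit periods, so $\max|\hat G|$ is at most a polynomial times $\max|G|$.

*Step 2: a score for reported counts.* Consider a segment with modes $\mu$, and write $e_t=e(\omega_{k,t})$. For a reported count vector $\hat n$, set
$$\ell^0(\hat n)=\|\hat n\|_2^2-2\Big\langle\hat n,\sum_te_t\Big\rangle+\sum_{t\ne t'}\langle e_t,e_{t'}\rangle+S.$$
This is $O(S^2)$ and depends only on $\hat n$, $\mu$ and $k$'s counts. Conditional independence and (2) give
$$E^0[\ell^0(\hat n)\mid w]=\|\hat n-n_i\|_2^2.$$

By (5), the true conditional mean differs negligibly from this. Write that mean as $\bar\ell(\hat n,n_i,\mu)$, and put $\ell(\hat n)=\ell^0(\hat n)-\bar\ell(\hat n,\hat n,\mu)$. For large $S$,
$$E[\ell(n_i)\mid w]=0,\qquad E[\ell(\hat n)\mid w]\ge\tfrac12\quad(\hat n\ne n_i). \tag{10}$$

*Step 3: removing the information in earlier reports.* Player $i$ may learn about $k$'s counts from reports made before her own slot. To neutralize this, define
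$$W_s=\prod_{t\text{ in audit }s}\frac1{|Y|\Pr(y_{i,t}\mid a_{i,t},\alpha_{-i,t})}.$$
By (H1), this is a polynomially bounded function of $(\theta,o)$.

Condition on everything through segment $s$. Weighting by $W_s$ makes $i$'s signals in audit $s$ i.i.d. uniform. The weighted law $\tilde P(\cdot\mid h^s)$ of her report therefore depends only on her own history $h^s$. The true probability of any report is at most $|Y|^{NL}$ times its weighted probability.

Let $\ell_s$ be the score of her report on segment $s$. By (10),
$$E[W_s\ell_s]\ge\tfrac12E\big[\tilde P(\text{false report}\mid h^s)\big]\ge\tfrac12|Y|^{-NL}\Pr(\text{report $s$ is false}). \tag{11}$$
If she always reports truthfully, then $E[W_s\ell_s]=0$.

*Step 4: the payment.* Let $\hat{\mathbf n}$ be her reported counts, which are determined by $o$. Put
$$G=\Phi(\theta,\hat{\mathbf n},o)-\tau\sum_sW_s\ell_s,\qquad\Psi=\hat G.$$
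Take $\tau=S^{-C}$, with the constant $C$ large enough that $|\Psi|\le1$ for large $S$.

Replacing $\mathbf n$ by $\hat{\mathbf n}$ increases $E\Phi$ by at most
$$2\max|\Phi|\sum_s\Pr(\text{report $s$ is false}).$$
Since $\Phi$ is negligible, $2\max|\Phi|\le\frac12\tau|Y|^{-NL}$ for large $S$. Now (11) gives $E\Psi\le E\Phi$, and truthful reporting gives equality. ∎

## 8. The broadcast lemma

The controller hears the other messages only through noisy anonymous meetings, and $i$ can interfere. The code conveys each bit by *silence*, that is, by action $0$. Interference can destroy silence but cannot make it more likely.

Write $m=(m_k,m')$, where $m'$ lists the messages of the players other than $i$ and $k$.

**Lemma 9.** Let $F(m)=O(S)$. For large $S$, the controller can compute a transfer $\pi_i$ with the following properties.

(a) Given everything before the broadcast, including the messages, every strategy of $i$ satisfies
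$$E\Big[\sum_{t\text{ in broadcast}}\delta^tu_i(\mathbf a_t)+\pi_i\Big]\le F(m).$$
Equality holds if $i$ plays $0$ whenever another player is sending.

(b) The transfer always lies within $O(\sqrt S\log S)$ of the interval $[\min_{m'}F(m_k,m'),\ \max_{m'}F(m_k,m')]$.

*Proof.* Call $i$ *obedient* if she plays $0$ whenever another player is sending. The transfer is the sum of two parts.

*First part.* Put $\chi_t=\sum_{a\ne0}z_a(\omega_{k,t})$. By (1), its mean is the number of players other than $k$ who do not play $0$.

When another player is sending, charge $i$ the amount $2\delta^t\chi_t$. Since $|u|\le1$, action $0$ maximizes her expected stage payoff net of this charge.

When $i$ is sending, charge her $\delta^t\big((N-1)g(\omega_{k,t})-(N-2)u(0,0)\big)$. In expectation, this exactly cancels her stage payoff.

Her expected broadcast payoff net of these charges is thus maximized by obedience. Call the maximum $F_1(m)$. It is $O(\sqrt S\log S)$, as is the total charge on every path. Put $F_2=F-F_1$.

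*Second part.* In each period, $k$ privately tosses a coin with heads probability $\frac12+\chi_t/(2C_z)$. An interval is *quiet* if its fraction of heads is at most $\frac12+1/(4C_z)$. A profile $m''$ of messages of the players other than $i,k$ is *accepted* if all intervals labelled by its bits are quiet.

Under obedience, Hoeffding's inequality shows that the accepted set is exactly $\{m'\}$, except with probability $O(\log S)\exp(-c\sqrt S)$ for some $c>0$.

Fix $m_k$, and let $f_0=\min_{m'}F_2(m_k,m')-1$. For a function $f$ on these message profiles, define
$$\operatorname{pay}(f)=\max\big(\{f_0\}\cup\{f(m''):m''\text{ is accepted}\}\big).$$
Let $E_{m'}$ denote expectation under obedience when $m'$ is sent. On the cube $\|f-F_2(m_k,\cdot)\|_\infty\le1$, consider the continuous map
$$f\longmapsto\Big(F_2(m_k,m')+f(m')-E_{m'}\operatorname{pay}(f)\Big)_{m'}.$$
When only $m'$ is accepted, $\operatorname{pay}(f)=f(m')$. So
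$$|f(m')-E_{m'}\operatorname{pay}(f)|\le O(S\log S)\exp(-c\sqrt S)\le1$$
for large $S$. The map sends the cube into itself, and Brouwer's theorem gives a fixed point $f$. It satisfies $E_{m'}\operatorname{pay}(f)=F_2(m_k,m')$ for every $m'$. The second part of the transfer is $\operatorname{pay}(f)$.

Under obedience the relevant coins are independent. Under any strategy, each has conditional heads probability, given the earlier coins, at least as large as under obedience. We can therefore couple the two coin sequences so that a deviation only adds heads. Adding heads shrinks the accepted set and cannot raise $\operatorname{pay}(f)$. This proves (a).

Finally, $\operatorname{pay}(f)$ lies between $\min_{m'}F_2-1$ and $\max_{m'}F_2+1$. This proves (b). ∎

## 9. Proof of Theorem 1

Choose $\Gamma=O(S)$ such that $\Gamma\ge|T_\delta V_i(x_k)-\hat U(m)|+\rho RS$ for all $m$. Let $Z_s$ and $\varphi_s$ be the functions of Lemma 4(c) for segment $s$. Put
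$$\psi_r=\min\{\Pr(\mathcal E_r\mid h^r),\ \zeta\},\qquad
\Phi=-x_k\Gamma\sum_s\varphi_s+1\{x_k=+1\}\,\Gamma\sum_r\psi_r .$$
By Lemmas 4 and 7, $\Phi$ is a negligible function of $(\theta,\mathbf n,o)$. Let $\Psi$ be given by Lemma 8, and define
$$F(m)=T_\delta V_i(x_k)-\hat U-x_k\Gamma\sum_sZ_s-1\{x_k=+1\}\,\Gamma\sum_r1_{\mathcal E_r}+\Psi .$$
Then $F=O(S)$. Let $\pi_i$ be the transfer given by Lemma 9. We check the two properties in Lemma 3.

**Incentives.** Apply Lemmas 9(a), 5, 8 and 4(c). For every $x_{-i}$ and every strategy of $i$,
$$E\Big[\sum_{t<T}\delta^tu_i(\mathbf a_t)+\pi_i\Big]
\le T_\delta V_i(x_k)-1\{x_k=+1\}\,\Gamma\sum_rE\big[\Pr(\mathcal E_r\mid h^r)-\psi_r\big]
\le T_\delta V_i(x_k).$$
The strategies $\sigma_i^{\pm1}$ report truthfully and are obedient in the broadcast, so for them the first inequality is an equality. By Lemma 7, so is the second.

**Signs.** We claim that every message profile satisfies
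$$x_kF(m)\le-\rho RS+o(S). \tag{12}$$
By Lemma 4(c),
$$\Gamma\sum_sZ_s\ge\Gamma\,1\{\text{some segment is irregular}\}-O(1).$$
If some segment is irregular, or if $x_k=+1$ and a conviction occurs, then (12) follows from the choice of $\Gamma$.

Otherwise Lemma 6 gives $x_k(\hat U-RSv_i)\ge2\rho RS$. Since $T_\delta=RS+o(S)$ and $V_i(x_k)=v_i+\rho x_k$, (12) again follows.

The controller's own message $m_k$ contains $x_k$. So (12) and Lemma 9(b) give $x_k\pi_i\le0$ on every path, once $S$ is large.

Fix $S$ large enough for all players. This fixes $T$. Condition (4) holds for all $\delta$ near $1$, and the transfers are bounded uniformly over these $\delta$. Lemma 3 completes the proof. ∎

## 10. Scope

As in [4] and [14], the population is fixed before $\delta$ tends to one. The patience our construction requires depends on the population and on the noise, and we make no claim that it is moderate. A rating system may therefore still be valuable at a given discount factor. It is not needed for limit efficiency.

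The theorem assumes uniform matching and full support, so it complements the perfect-monitoring theorem of [4] and does not contain it. It also leaves open the nongeneric monitoring structures that violate (H3), such as those in which both partners always see the same signal.
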